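\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Almost Forests]{Almost Forests and Independence Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Kalai and Meshulam asked how far the homology of independence complexes controls the chromatic number. Scott and Seymour proved that a constant bound on the total Betti numbers of all induced subgraphs bounds the chromatic number. We study bounds that grow with the order of the subgraph.

For every $\eps>0$ we construct graphs of arbitrarily large fractional chromatic number in which every subgraph becomes a forest once an $\eps$--fraction of its vertices is removed. The order of such graphs has no primitive recursive bound. They show that subexponential growth of Betti numbers implies neither bounded chromatic number for triangle-free graphs, nor a fractional Helly theorem for flag complexes.

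In the other direction, if the Euler characteristics of the induced subgraphs of order $m$ are at most $\exp(Cm^{1-\eps})$ in absolute value, then a graph of order $n$ and clique number $\omega$ has chromatic number $O(\omega^{O(1)}\log\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

The independent sets of a graph $G$ form a simplicial complex $\ind(G)$. For a forest it is contractible or a homotopy sphere. This was proved by Ehrenborg and Hetyei \cite{EH}, and Engstr\"om \cite{E1} derived it from his fold lemma. Kalai and Meshulam conjectured that graphs which resemble forests in this respect have small chromatic number. After a first step by Bonamy, Charbit and Thomass\'e \cite{BCT}, Scott and Seymour \cite{SS} confirmed this when the total Betti number $b(H)$ of $\ind(H)$ is bounded over all induced subgraphs $H$. Kalai and Meshulam also proposed polynomial growth of Betti numbers as a hypothesis for Helly-type theorems, see \cite{BK}. For a triangle-free graph $G$ with $n$ vertices we arrive at this picture:
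\begin{center}
\begin{tabular}{l|l|l}
Bound on $b(H)$ for $|H|=m$ & Chromatic number of $G$ & Source\\
\hline
constant & bounded & \cite{SS}\\
$\exp(Cm^{1-\eps})$ & $O(\log\log n)$ & Theorem \ref{thm:upper}\\
$\exp(o(m))$ & can be unbounded & Theorem \ref{thm:betti}
\end{tabular}
\end{center}

The last row rests on our main result, Theorem \ref{thm:main}. Erd\H{o}s \cite{Er} found graphs of large chromatic number whose small subgraphs are forests. We find graphs of large fractional chromatic number in which \emph{all} subgraphs are almost forests. The closest earlier results concern subgraphs of bounded degree. Janzer, Steiner and Sudakov \cite{JSS} obtained large fractional chromatic number without $4$--regular subgraphs, and Nguyen and Walczak \cite{NW} present graphs of large chromatic number whose subgraphs of maximal degree at most a given $\Delta$ are $2$--degenerate. In our graphs these subgraphs have average degree at most $2+2\eps\Delta$. On the topological side, Engstr\"om \cite{E3} showed that in certain Ramanujan graphs of large chromatic number, the subgraphs with fewer than $n^{0.003}$ vertices have smaller Betti numbers than some planar graph of the same order. We get $b(H)\leq 2^{\eps|H|}$ with no restriction on $H$.

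The construction is in Section 2 and its topological consequences are in Section 3. The middle row is proved in Section 4. It falls short of a complete answer: we do not know whether $\log\log n$ can be replaced by a constant, even for polynomial growth.

\section{Almost forests}

Graphs are finite and simple, and $|G|$ is the number of vertices. Let $\varphi(G)$ be the least number of vertices whose removal from $G$ leaves a forest.

\begin{definition}
A graph is an \emph{$\eps$--forest} if $\varphi(H)\leq\eps|H|$ for each of its subgraphs $H$.
\end{definition}

An $\eps$--forest has no cycle shorter than $1/\eps$. We will assemble $\eps$--forests along hypergraphs. If $F$ is a set of edges of a hypergraph, its \emph{incidence graph} $I(F)$ joins each $e\in F$ to the vertices in $e$. Let $\tau(F)$ be the least number of hypergraph vertices whose removal from $I(F)$ leaves a forest.

\begin{definition}
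A hypergraph is \emph{$\delta$--thin} if $\tau(F)\leq\delta(|F|-2)$ for every set $F$ of at least two edges. The \emph{density} of a nonempty hypergraph is the number of edges divided by the number of vertices.
\end{definition}

Note that $\tau(F)=0$ if $|F|\leq1$. The term $-2$ is what makes Lemma \ref{lem:halve} work.

\begin{lemma}\label{lem:glue}
Let $F$ be a set of edges of a hypergraph. Suppose that a graph is the union of edge-disjoint subgraphs $G_e$, $e\in F$, with $V(G_e)\cap V(G_{e'})\subseteq e\cap e'$ for $e\neq e'$. Then some set of at most $\tau(F)$ vertices meets every cycle that is not contained in a single $G_e$.
\end{lemma}

\begin{proof}
Let $Y$ be a set of $\tau(F)$ hypergraph vertices meeting all cycles of $I(F)$. Cut a cycle as in the statement into maximal paths that each lie in one $G_e$. This gives a closed walk $e_1v_1e_2v_2\cdots e_rv_re_1$ in $I(F)$, where the $v_j$ are distinct vertices of the cycle and $e_1\neq e_2$. The walk joins $e_2$ to $e_1$ without using $v_1$, so it contains a cycle of $I(F)$. Hence some $v_j$ is in $Y$.
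\end{proof}

The first hypergraphs are random, with layers of very different sizes as in the work of Pyber, R\"odl and Szemer\'edi \cite{PRS}. What matters is that the constant does not depend on the uniformity.

\begin{lemma}\label{lem:base}
For all $u\geq2$ and $K\geq 1$ there is a $21$--thin $u$--uniform hypergraph of density at least $K$.
\end{lemma}

\begin{proof}
Take an integer $D\geq\max(4K,2^{u+5})$, put $D_i=D^{2^{i-1}}$, and let $n$ be a large multiple of $D_u$. Take disjoint layers $V_1,\ldots,V_u$ with $|V_i|=n/D_i$. Choose $n$ edges independently, each with one uniformly random vertex from every layer.

Fix a set $F$ of $s\geq 1$ of the $n$ choices and put $t=n/s$. Call $V_i$ \emph{small} if $D_i\geq t$, and \emph{large} if $D_i^2\leq t$. The small layers have at most $2s$ vertices altogether. Since $D_{i+1}=D_i^2$, at most one layer is neither small nor large, and $F$ uses at most $s$ of its vertices.

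If there is a large layer, then $t\geq D$. Reveal the at most $us$ choices that $F$ makes in large layers one at a time. Each repeats an earlier one with conditional probability at most $s/|V_i|=D_i/t\leq t^{-1/2}$. So the probability of $4s$ or more repetitions is at most $2^{us}t^{-2s}$. There are at most $(3t)^s$ sets $F$ of size $s$, and
\[(3t)^s\,2^{us}\,t^{-2s}\leq(3\cdot2^u/D)^s\leq10^{-s}.\]
Thus, with probability at least $8/9$, every $F$ has at most $7|F|$ vertices that lie in two or more of its edges. Removing them shows that $\tau(F)\leq7|F|$.

The expected number of pairs of edges that agree in two layers is at most $\binom n2\binom u2(D_u/n)^2\leq u^2D_u^2/4$. So there is an outcome with the property above and at most $u^2D_u^2$ such pairs. Discard one edge from each pair. Now $\tau(F)=0$ if $|F|=2$, and $\tau(F)\leq7|F|\leq21(|F|-2)$ if $|F|\geq3$. At least $n/2$ edges remain, on at most $2n/D$ vertices.
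\end{proof}

Partite amalgamation was introduced by Ne\v{s}et\v{r}il and R\"odl \cite{NR} to increase the girth. It also halves $\delta$.

\begin{lemma}\label{lem:halve}
For all $\delta>0$, $u\geq2$ and $K\geq 1$ there is a $\delta$--thin $u$--uniform hypergraph of density at least $K$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:base} it is enough to assume the statement for $2\delta$, with all $u$ and $K$, and to prove it for $\delta$. We construct hypergraphs $P_0,\ldots,P_u$. The vertices of each are split into $u$ parts, and every edge has one vertex in each part.

Let $P_0$ consist of two disjoint edges. Given $P_{i-1}$, let $w\geq2$ be the size of its $i$th part, and take a $2\delta$--thin $w$--uniform hypergraph $\mathcal H$ of density at least $uK$. For each edge $e$ of $\mathcal H$ take a copy $P^e$ of $P_{i-1}$ and identify its $i$th part with $e$, keeping the copies otherwise disjoint. The result is $P_i$, and its $i$th part is $V(\mathcal H)$.

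The $i$th part of $P_i$ has at most $|E(P_i)|/(uK)$ vertices. For every other part, the ratio between its size and the number of edges is the same as in $P_{i-1}$. Hence $P_u$ has density at least $K$.

Clearly $P_0$ is $\delta$--thin. Assume that $P_{i-1}$ is, and let $F$ be a set of at least two edges of $P_i$. Let $F_e$ be the set of those in $P^e$, and put $A=\{e\mid |F_e|\geq2\}$. If $F_e$ is a single edge, then it has at most one vertex in common with the other edges of $F$, and it lies on no cycle of $I(F)$. Lemma \ref{lem:glue}, applied to the graphs $I(F_e)$ for $e\in A$, gives
\[\tau(F)\leq\tau(A)+\sum_{e\in A}\tau(F_e).\]
If $|A|\leq1$, this is at most $\delta(|F|-2)$. If $|A|\geq2$, it is at most
\[2\delta(|A|-2)+\delta(|F|-2|A|)=\delta(|F|-4).\]
So $P_i$ is $\delta$--thin.
\end{proof}

The graphs are now built as in the construction of Descartes \cite{De}, but with random matchings. As in \cite{JSS}, every layer gets the same weight. For a graph with vertex weights, let $\alpha_w$ be the largest weight of an independent set.

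\begin{theorem}\label{thm:main}
For all $\eps>0$ and $k\geq 1$ there is an $\eps$--forest with fractional chromatic number greater than $k$. More precisely, it has nonnegative rational vertex weights such that $\alpha_w$ is less than $1/k$ of the total weight.
\end{theorem}

\begin{proof}
A \emph{$y$--random} set contains each vertex independently with probability $y$. We prove by induction on $t\geq 1$ that for every $\eta>0$ there is a random graph $G$, on a fixed vertex set with fixed rational weights of total $t$, such that
\begin{itemize}
\item[(i)] $G$ is always an $\eta$--forest;
\item[(ii)] $\mathbb E\,\alpha_w(G[A])\leq2\sqrt{ty}+\eta$ whenever $0\leq y\leq1$ and $A$ is a $y$--random set independent of $G$.
\end{itemize}
This suffices: with $y=1$, $\eta=\min(\eps,1)$ and $t$ large, some outcome has $\alpha_w\leq2\sqrt t+1<t/k$.

For $t=1$ take a single vertex. To pass to $t+1$, let $G$ be the random graph for $t$ and $\eta/4$. Choose an integer $u\geq\max(2,4t|G|^2/\eta)$. By Lemma \ref{lem:halve} there is an $\eta/2$--thin $u$--uniform hypergraph with vertex set $S$ and $m\geq(4t/\eta)^2|S|$ edges. For each edge $e$ take a sample $G_e$ of $G$ on new vertices, and a uniformly random map $f_e:V(G_e)\to e$, all independently. If $f_e$ is injective, join each $v\in V(G_e)$ to $f_e(v)$. Otherwise add no edges. Let $G'$ be the resulting graph on $S$ and all the $V(G_e)$. Divide the weights in each $G_e$ by $m$, and give $s\in S$ the weight $\deg(s)/(um)$, with the degree taken in the hypergraph. The total weight is $t+1$.

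Let $H$ be a subgraph of $G'$, and let $F$ be the set of $e$ for which $G_e$ meets $H$. Then $|F|\leq|H|$. A vertex of $S$ has at most one neighbor in $G_e$, so adding the edges from $G_e$ to $S$ to the graph $G_e$ creates no cycle. By Lemma \ref{lem:glue},
\[\varphi(H)\leq\tau(F)+\sum_{e\in F}\varphi(H\cap G_e)\leq\tfrac\eta2|H|+\tfrac\eta4|H|.\]
This proves (i).

If $ty\leq1$, then (ii) holds because the expected weight of $A$ is $(t+1)y\leq2\sqrt{(t+1)y}$. Assume that $ty>1$. For $J\subseteq S$ put $x_e=|J\cap e|/u$, so that the weight of $J$ is $w(J)=\frac1m\sum_ex_e$. Let $Z_e(J)$ be the largest weight, before division by $m$, of an independent set of $G_e$ inside $A\setminus f_e^{-1}(J)$. The part of this set in $G_e$ is $y(1-x_e)$--random and independent of $G_e$. Hence
\[\mathbb E\,Z_e(J)\leq2\sqrt{ty(1-x_e)}+\tfrac\eta4\leq2\sqrt{ty}-x_e+\tfrac\eta4 .\]
So the average $Z(J)=\frac1m\sum_eZ_e(J)$ satisfies $w(J)+\mathbb E\,Z(J)\leq2\sqrt{ty}+\eta/4$. For fixed $J$ the variables $Z_e(J)$ are independent with values in $[0,t]$. Hoeffding's bound for the maximum of $2^{|S|}$ such averages gives
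\[\mathbb E\max_{J\subseteq S}\bigl(Z(J)-\mathbb E\,Z(J)\bigr)\leq t\sqrt{\frac{|S|\ln2}{2m}}\leq\frac\eta4 .\]
Let $\theta$ be the fraction of the maps $f_e$ that are not injective. Then $\mathbb E\,t\theta\leq t|G|^2/u\leq\eta/4$. An independent set of $G'[A]$ that meets $S$ in $J$ has weight at most $w(J)+Z(J)+t\theta$. Therefore $\mathbb E\,\alpha_w(G'[A])\leq2\sqrt{ty}+3\eta/4$, which proves (ii).
\end{proof}

A subgraph $H$ of an $\eps$--forest with maximal degree $\Delta$ has at most $(1+\eps\Delta)|H|$ edges. This is the bound on the average degree stated in the introduction.

Our graphs are enormous, and they have to be. For positive integers $x$ let $\lambda_1(x)=\lceil\log_2x\rceil$, and let $\lambda_{r+1}(x)$ be the number of times that $\lambda_r$ must be applied to take $x$ to $1$. This is the inverse Ackermann hierarchy. Each $\lambda_r$ is nondecreasing, unbounded and at most $\lambda_1$.

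\begin{proposition}\label{prop:ack}
For each $r\geq 1$ there is a $C$ such that every $2^{-r-2}$--forest with maximal degree at most $\Delta$, where $\Delta\geq2$, has average degree at most $C\lambda_r(\Delta)$.
\end{proposition}

\begin{proof}
Call a graph \emph{$r$--light} if $\varphi(H)\leq2^{-r-2}|E(H)|$ for all subgraphs $H$. It is enough to check subgraphs of minimal degree at least two, so $2^{-r-2}$--forests are $r$--light. We prove the bound for $r$--light graphs by induction. By \cite{PRS}, a graph whose average degree exceeds a suitable constant times $\log\Delta$ has a $3$--regular subgraph $H$. Such an $H$ has $\varphi(H)\geq|E(H)|/6$, which settles $r=1$.

Let the integer $C$ work for $r$. Take an $(r+1)$--light graph of average degree at least $4d$, where $d$ is a large integer. It has a bipartite subgraph of minimal degree at least $d$, with sides $|L|\geq|R|$. Keep exactly $d$ edges at each vertex of $L$, and measure degrees in what is left. By induction, at most $C\lambda_r(d^4)|L|\leq d|L|/4$ edges end at vertices of $R$ with degree at most $d^4$. So at least half of $L$ has at least $d/2$ neighbors of degree greater than $d^4$.

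Put $f(x)=(C\lambda_r(x))^2$, $\Delta_0=\Delta$ and $\Delta_{j+1}=f(\Delta_j)$, and let $m$ be the first index with $\Delta_m\leq d^4$. As $d$ is large, $f(x)<x$ and $f(f(x))\leq\lambda_r(x)$ for $x>d^4$. Hence $m\leq2\lambda_{r+1}(\Delta)$, and it remains to show that $m\geq d/2$.

Suppose not. For $j<m$ let $W_j$ be the set of vertices of $R$ with degree at most $\Delta_j$ and greater than $\max(\Delta_{j+1},d^4)$. For some $j$, at least $|L|/d$ vertices of $L$ have two neighbors in $W_j$. Replace each of them by one edge between two such neighbors. There are no $4$--cycles, so we get a simple graph on $W_j$. It is $r$--light, since its subdivision is $(r+1)$--light, and its maximal degree is at most $\Delta_j$. But
\[|W_j|\leq\frac{d|L|}{\max(\Delta_{j+1},d^4)}\leq\frac{|L|}{d\,C\lambda_r(\Delta_j)},\]
so its average degree is at least $2C\lambda_r(\Delta_j)$, a contradiction.
\end{proof}

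A graph with chromatic number greater than $k$ has a subgraph of minimal degree at least $k$. Hence no primitive recursive function of $k$ and $1/\eps$ bounds the order of the graphs in Theorem \ref{thm:main}.

\section{Independence complexes}

Write $N(v)$ for the set of neighbors of $v$, and $N[X]$ for the set $X$ together with all its neighbors.

\begin{definition}
The \emph{total Betti number} $b(G)$ is the sum of the reduced Betti numbers of $\ind(G)$ over a fixed field. The graph without vertices has $b=1$.
\end{definition}

We use two facts from \cite{E1}. A forest has $b\leq1$. And if $v\neq w$ and $N(v)\subseteq N(w)$, then $\ind(G)\simeq\ind(G\setminus w)$; this is the fold lemma. The next bound is essentially from \cite{E2}.

\begin{lemma}\label{lem:fvs}
Every graph satisfies $b(G)\leq2^{\varphi(G)}$.
\end{lemma}

\begin{proof}
The link of $v$ in $\ind(G)$ is $\ind(G\setminus N[v])$ and its deletion is $\ind(G\setminus v)$. Their long exact sequence gives $b(G)\leq b(G\setminus v)+b(G\setminus N[v])$. Take $v$ from a smallest set meeting all cycles, and use induction on $\varphi(G)$.
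\end{proof}

A class is \emph{hereditary} if it is closed under taking induced subgraphs, or induced subcomplexes.

\begin{theorem}\label{thm:betti}
For all $\eps>0$ and $k\geq 1$ there is a triangle-free graph $G$ whose independent sets have fewer than $|G|/k$ vertices, such that $b(H)\leq2^{\eps|H|}$ for every induced subgraph $H$.

There is a hereditary class of triangle-free graphs on which $b(G)\leq 2^{o(|G|)}$, while the independence ratio comes arbitrarily close to zero. In particular its chromatic number is unbounded.
\end{theorem}

\begin{proof}
Assume that $\eps<1/3$, and take the weighted graph from Theorem \ref{thm:main}. Replace each vertex by an independent set of twins, of size proportional to its weight. This gives a triangle-free graph $G$ with the required bound on independent sets. By the fold lemma, deleting one of two twins from an induced subgraph $H$ does not change $b(H)$. When no twins of this kind are left, we have a subgraph of the $\eps$--forest, and Lemma \ref{lem:fvs} applies.

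Let $G_k$ be such a graph with $\eps=1/k$, and take the class of all induced subgraphs of all $G_k$. For any $K$, a member $H$ that is larger than $G_1,\ldots,G_K$ has $b(H)\leq2^{|H|/K}$.
\end{proof}

A class of complexes has the \emph{fractional Helly property of degree $d$} if for every $\alpha>0$ there is a $\beta>0$ such that each member with $n$ vertices and at least $\alpha\binom n{d+1}$ faces of dimension $d$ has a face with at least $\beta n$ vertices. Kalai and Meshulam conjectured this for hereditary classes with total Betti number $O(n^d)$, see \cite{BK}. A subexponential bound is not enough.

\begin{corollary}
There is a hereditary class of flag complexes with total Betti number $2^{o(n)}$ that has the fractional Helly property in no degree.
\end{corollary}

\begin{proof}
Take the independence complexes of the class in Theorem \ref{thm:betti}. By Ramsey's theorem there is an $R=R(d)$ such that any $R$ vertices of a triangle-free graph contain an independent set of size $d+1$. So the hypothesis holds with $\alpha=1/\binom R{d+1}$ for all members with at least $R$ vertices. The complex $\ind(G_k)$ has $n>k$ vertices and no face with $n/k$ or more.
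\end{proof}

\section{Holes of length divisible by three}

A \emph{ternary hole} is an induced cycle of length $6,9,12,\ldots$. Two vertex sets are \emph{anticomplete} if they are disjoint and no edge joins them. We write $\chi(S)$ for the chromatic number of $G[S]$, and $\chi^3(G)$ for the largest chromatic number of the set of vertices within distance three of a vertex. The following is the case $\rho=3$ of \cite[1.10]{SS}, restricted to triangle-free graphs.

\begin{theorem}[Scott and Seymour]\label{thm:SS}
Let $\mathcal C$ be a hereditary class of triangle-free graphs without induced cycles of length $90$. If there is a nondecreasing function $\phi$ with $\chi(G)\leq\phi(\chi^3(G))$ for all $G\in\mathcal C$, then $\chi$ is bounded on $\mathcal C$.
\end{theorem}

We need ternary holes of controlled length.

\begin{definition}
A \emph{$\rho$--ball} is a vertex set that induces a connected graph of radius at most $\rho$. A graph is \emph{$(M,\rho)$--compact} if every nonempty vertex set $S$ contains a $\rho$--ball $B$ with $\chi(B)\geq\chi(S)/M$.
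\end{definition}

A \emph{grading} of a vertex set is a partition into linearly ordered independent sets, called grades. The use of gradings, and of families of paths with a common end, comes from \cite{CSSS,SS}. The next two lemmas adapt these methods so that the bounds on $\chi$ are independent of $\rho$. For positive integers $M$ and $t$ put $f(t)=M(Mt+2)+2$.

\begin{lemma}\label{lem:grade}
Let $G$ be triangle-free and $(M,\rho)$--compact, and let $S$ be a graded set with $\chi(S)\geq f(t)$. Then there are adjacent $u,v\in S$ and a set $X\subseteq S$ of vertices with higher grades than both, such that $\chi(X)\geq t$, the graph $G[X]$ is connected with diameter at most $4\rho$, and $v$ has a neighbor in $X$ while $u$ has none.
\end{lemma}

\begin{proof}
Call a vertex \emph{initial} if it has the lowest grade in some $\rho$--ball $B\subseteq S$ with $\chi(B)\geq Mt+2$. The other vertices contain no such ball, so their chromatic number is less than $M(Mt+2)$. Hence the initial vertices do not induce a bipartite graph, and they contain a path $w',w,x$ with increasing grades. Let $B$ be a ball for $x$, and let $N=N(w)\cup N(w')$. Neighborhoods are independent, so $B\setminus N$ contains a $\rho$--ball $B'$ with $\chi(B')\geq t$. Let $X$ be $B'$ together with a shortest path in $G[B]$ from $B'$ to $N$. Only the last vertex of this path is in $N$, and it is adjacent to exactly one of $w$ and $w'$. Call that one $v$ and the other $u$.
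\end{proof}

\begin{lemma}\label{lem:comet}
For every $M$ there is a $c$ such that for all $\rho\geq4$, every triangle-free $(M,\rho)$--compact graph without ternary holes of length at most $27\rho$ has chromatic number at most $c$.
\end{lemma}

\begin{proof}
These graphs, for all $\rho\geq4$ together, form a hereditary class without induced $90$--cycles. By Theorem \ref{thm:SS} it suffices to get a contradiction when $\chi^3(G)\leq\kappa$ and $\chi(G)$ is large in terms of $M$ and $\kappa$.

Pass to a $\rho$--ball of large chromatic number, and let $L_0,L_1,\ldots$ be its distance levels from a center. Some level $Z=L_k$ has at least half of its chromatic number, and then $k\geq4$. Put $Y=L_{k-1}$. A \emph{comet of order $j$} consists of adjacent vertices $g_0\in L_{k-2}$ and $y_0\in Y$, a vertex $v\in Z$, a family of induced paths from $y_0$ to $v$ whose vertices form a set $Q\subseteq Y\cup Z$, and a set $C\subseteq Z\setminus Q$, such that
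\begin{itemize}
\item the lengths of the paths include $j+1$ consecutive residues modulo three, and are at most $1+j(4\rho+4)$;
\item $|Q\cap Y|\leq2j+1$, and $y_0$ is the only neighbor of $g_0$ in $Q$;
\item $G[C]$ is connected with diameter at most $4\rho$, and $v$ is the one and only vertex of $Q$ with a neighbor in $C$.
\end{itemize}
A vertex of $Y\setminus Q$ is \emph{free} if it has no neighbor in $Q\cup\{g_0\}$. Let $F$ be the set of vertices in $C$ with a free neighbor. The \emph{strength} of the comet is $\chi(F)$.

\emph{Starting a comet.} Order $Y$, and grade $Z$ by first neighbor in $Y$. Lemma \ref{lem:grade} gives $v$ and a set $C=X$ of large chromatic number. Let $y_0$ be the first neighbor of $v$ in $Y$, and let $g_0\in L_{k-2}$ be adjacent to $y_0$. The path $y_0v$ gives a comet of order zero. Every vertex of $C$ at distance at least three from $g_0$, $y_0$ and $v$ is in $F$, so the strength is at least $\chi(C)-3\kappa$.

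\emph{Increasing the order.} Given $t$, put $\beta=3f(t+5\kappa)+4$. We show that a comet of order $j\leq 1$ and strength at least $2f(t+2\beta)$ gives one of order $j+1$ and strength at least $t$. By a \emph{ray} we mean a shortest path $P=p_0p_1\cdots p_r$ in $G[C\cup\{v\}]$ with $p_0=v$. Any path of the comet followed by a ray is an induced path. Let $F(P)$ be the set of vertices in $F$ with a free neighbor that has a neighbor on $P$.

First suppose that $\chi(F(P))<\beta$ for all rays $P$. Some distance level from $v$ in $G[C\cup\{v\}]$ meets $F$ in a set $S$ with $\chi(S)\geq f(t+2\beta)$. This level is not independent, so its distance from $v$ is at least two. Order the previous level, and grade $S$ by first neighbor there. Lemma \ref{lem:grade} gives $u'$, $v'$ and $X$, with $\chi(X)\geq t+2\beta$. Take rays $P$ and $P'$ to $u'$ and $v'$ through their first neighbors. Extend each old path in two ways, by $P$ followed by $v'$, and by $P'$. Both extensions are induced, as there are no triangles, and their lengths differ by one. Only $v'$ has a neighbor in $X$. With $C=X$ we get a comet whose set $F$ contains $X\setminus(F(P)\cup F(P'))$, so its strength is at least $t$.

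Now suppose that $\chi(F(P))\geq\beta$ for some ray $P$. For a vertex $x$ with a neighbor on $P$, let $i(x)$ be the least index of such a neighbor. The vertices of $C$ with a neighbor on $P$ are properly colored by $i(x)$ modulo four, since $P$ is a shortest path. Remove them from $F(P)$. Order the free vertices with a neighbor on $P$ so that $i$ is nondecreasing, and let $y(z)$ be the first of them adjacent to $z\in F(P)$. The rest of $F(P)$ contains a set $S$ with $\chi(S)\geq f(t+5\kappa)$ on which $i(y(z))$ is constant modulo three. Grade $S$ by $y(z)$. Lemma \ref{lem:grade} gives $u'$, $v'$ and $X$, with $\chi(X)\geq t+5\kappa$. Put $a=y(u')$ and $a'=y(v')$, and extend each old path by
\[p_0\cdots p_{i(a)}\,a\,u'\,v'\qquad\text{and by}\qquad p_0\cdots p_{i(a')}\,a'\,v'.\]
The new paths are induced, because $a$ and $a'$ are free, $a$ is not adjacent to $v'$, and $u'$ and $v'$ have no neighbors on $P$. The lengths of the two extensions differ by one modulo three. By the grading, $a$ and $a'$ have no neighbors in $X$, so $C=X$ gives a comet. Put $i=\max(i(a),i(a'))$. If $z\in X$, then $i(y(z))\geq i$. If moreover $z$ is at distance at least three from $p_i$, $a$, $a'$, $u'$ and $v'$, then $y(z)$ is still free. So the strength is at least $t$.

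\emph{Closing the comet.} We have now obtained a comet of order two with strength greater than $5\kappa$. Choose $z\in F$ at distance at least four from all vertices of $Q\cap Y$, a free neighbor $y$ of $z$, and a neighbor $g\in L_{k-2}$ of $y$. Then $g\neq g_0$, and $g$ has no neighbor in $Q$. Let $R$ be a shortest path from $v$ to $y$ with interior in $C$. Let $R'$ be a shortest path from $g$ to $g_0$ with interior in $L_0\cup\cdots\cup L_{k-3}$. Each path of the comet forms an induced cycle together with $R$, $yg$, $R'$ and $g_0y_0$. Its length is at most
\[(8\rho+9)+(4\rho+2)+2\rho+2\leq27\rho .\]
All three residues occur, so one of these cycles is a ternary hole, a contradiction.
\end{proof}

Compactness will come from ball growing, in the manner of Kierstead, Szemer\'edi and Trotter \cite{KST}.

\begin{lemma}\label{lem:layer}
For every positive integer $a$ there is a $c$ with the following property. If $L\geq3$, and $G$ is triangle-free, has no ternary hole of length at most $L$, and has a set $X$ with $|X|\leq L^a$ and $N[X]=V(G)$, then $\chi(G)\leq c$.
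\end{lemma}

\begin{proof}
Since $\chi(G)\leq2|X|$, we may assume that $L$ is large in terms of $a$. Put $M=4a+2$, $s=\lceil\sqrt L\rceil$ and $\rho=5s\lceil\log_2(2L^{2a})\rceil+2$. Then $27\rho\leq L$.

We claim that an induced subgraph $H$, with no induced matching of more than $L^{2a}$ edges, is $(M,\rho)$--compact. Let $S\subseteq V(H)$. We may assume that $H[S]$ has no isolated vertices. Each of its vertices is then within distance two of a fixed maximal induced matching. So $S$ splits into at most $2L^{2a}$ sets that are $2$--balls. Contract them, and let $N$ be the order of the resulting graph. Grow a ball around a vertex until the next distance level has at most $1/s$ times as many vertices as the ball. As $(1+1/s)^s\geq2$, its radius is at most $s\log_2N$. Remove the ball and that level, and continue in what remains. This covers all but $N/s$ vertices by pairwise anticomplete balls. Repeat with the uncovered vertices. Since $s^M>N$, nothing is left after $M$ rounds. Back in $H[S]$, we have covered $S$ by $M$ families of pairwise anticomplete $\rho$--balls, and one of the balls has chromatic number at least $\chi(S)/M$. This proves the claim. By Lemma \ref{lem:comet}, every such $H$ has $\chi(H)\leq c_1$, where $c_1$ depends only on $a$.

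In particular $X$ has a proper coloring with $c_1$ colors. Choose a neighbor $\pi(x)\in X$ for each $x\notin X$, and let $S$ be the set of $x$ for which $\pi(x)$ has a given color. Suppose that $xy$ and $x'y'$ are anticomplete edges in $S$, with $\pi(x)=\pi(x')=p$ and $\pi(y)=\pi(y')=q$. There are no triangles and $p$ and $q$ have the same color, so $p,x,y,q,y',x'$ is an induced $6$--cycle, which is excluded. Hence induced matchings in $S$ have at most $|X|^2$ edges, and $\chi(S)\leq c_1$. Altogether $\chi(G)\leq c_1+c_1^2$.
\end{proof}

Let $\omega(G)$ be the clique number, and $\tilde\chi$ the reduced Euler characteristic. Since $|\tilde\chi(\ind(H))|\leq b(H)$, the next theorem also applies to Betti numbers.

\begin{theorem}\label{thm:upper}
For all $C>0$ and $0<\eps<1$ there is a $c$ with the following property. If $G$ has $n\geq4$ vertices, and
\[|\tilde\chi(\ind(H))|\leq\exp(C|H|^{1-\eps})\]
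for all induced subgraphs $H$, then $\chi(G)\leq c\,\omega(G)^c\log_2\log_2n$.
\end{theorem}

\begin{proof}
The independence complex of a cycle of length divisible by three is a wedge of two spheres of the same dimension \cite{K}, and $|\tilde\chi(\ind(H))|$ is multiplicative over components. So if $G$ has $m$ pairwise anticomplete induced cycles, with lengths divisible by three and at most $L$, then $2^m\leq\exp(C(mL)^{1-\eps})$. Hence there is an integer $a=a(C,\eps)$ such that
\begin{equation}\label{eq:few}
mL\leq L^a\qquad\text{for all }L\geq3 .
\end{equation}

Assume first that $G$ is triangle-free. Put $L_j=3^{2^j}$ and $G_0=G$. Suppose that $G_j$ has no ternary hole of length at most $L_j$. Let $X_j$ be the vertex set of a maximal family of pairwise anticomplete ternary holes in $G_j$ of length at most $L_{j+1}$. By \eqref{eq:few}, $|X_j|\leq L_j^{2a}$. So by Lemma \ref{lem:layer} the set $N[X_j]$, taken in $G_j$, has chromatic number bounded in terms of $a$. Removing it gives a graph $G_{j+1}$ with no ternary hole of length at most $L_{j+1}$. Once $L_j\geq n$, the lemma applies to all of $G_j$. Thus $\chi(G)\leq h$, where $h=O(\log\log n)$.

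The general case follows by an argument of Wagon \cite{W}. Put $\omega=\omega(G)$. We show by induction on $m$ that an induced subgraph without $m+1$ pairwise anticomplete triangles has chromatic number at most $h\omega^{3m}$. The triangle-free case is done, so take a largest clique $K$, with $|K|\geq3$. The vertices outside $K$ with three or more non-neighbors in $K$ are covered by $\binom{|K|}3$ sets, each anticomplete to a triangle. Induction applies to these sets. All other vertices, including those of $K$, are covered by $\binom{|K|}2$ sets, each consisting of common neighbors of $|K|-2$ vertices of $K$. These sets are triangle-free. This gives the bound, and by \eqref{eq:few} we can take $m=3^a$.
\end{proof}

\section{Open questions}

Three problems remain.

\begin{question}
Can the factor $\log\log n$ in Theorem \ref{thm:upper} be removed, at least if $b(H)$ is bounded by a polynomial in $|H|$? Our proof spends new colors on each of the scales $L_j$.
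\end{question}

\begin{question}
Proposition \ref{prop:ack} is about forests and not about homology. How small can a triangle-free graph of chromatic number $k$ be, if $b(H)\leq2^{\eps|H|}$ for all its induced subgraphs $H$?
\end{question}

\begin{question}
Does a bound $b(H)\leq\exp(C|H|/\log|H|)$, for all induced subgraphs with at least two vertices, bound the chromatic number of a triangle-free graph?
\end{question}

\end{document}
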